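\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\met}{\mathcal{MET}}
\newcommand{\mo}{\mathcal{MET}^{\,sec<0}}
\newcommand{\To}{\mathcal{T}^{\,sec<0}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\End}{\operatorname{end}}
\newcommand{\p}{\partial}
\newcommand{\eop}{\hfill$\square$}

\begin{document}

\title{Bundles with Negatively Curved Fibers\\ and the Fixed Point Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Farrell and Ontaneda proved that the map which forgets the metrics on a bundle with negatively curved fibers over $\bS^{2p-4}$, $p$ prime, is in general not one-to-one. We give a short proof of their theorem, together with its homological and pinched versions. One formula, a fixed point index on the sphere at infinity, maps the $k$-th homotopy group of the Teichm\"uller space of negatively curved metrics to the stable stem $\pi^s_{k+1}$. We evaluate it on an explicit family of metrics. No pseudoisotopy theory, algebraic $K$-theory, surgery or controlled topology is needed. There is also no stable range: fibers of dimension at least $9$ suffice for every $p$.
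\end{abstract}

\section*{Section 0. Introduction.}

For a closed smooth manifold $M$ write $\met(M)$ for its space of Riemannian metrics, in the smooth topology, and $DIFF_0(M)$ for the group of diffeomorphisms homotopic to the identity. The group $\R^+\times DIFF_0(M)$ acts by rescaling and pushing forward, and it preserves the subspace $\mo(M)$ of metrics with negative sectional curvature. The two orbit spaces are the Teichm\"uller spaces $\cT(M)\supset\To(M)$. When $M$ is negatively curved they classify, over a simply connected pointed space $X$, smooth $M$-bundles and $M$-bundles with negatively curved fibers \cite{FO3}. Forgetting the metrics is the map
$$F_X:[X,\To(M)]\longrightarrow [X,\cT(M)]$$
induced by the inclusion. Our manifolds will be hyperbolic, and the hyperbolic metric will be the base point. The following is known when $X$ is a sphere.

\begin{enumerate}
\item $F_{\bS^k}$ can be nonzero \cite{FO1}, even rationally \cite{BFJ}.
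\item In high dimensions $\mo(M)$ has many nonzero homotopy classes \cite{FO2}. They come from diffeomorphisms and vanish in $\To(M)$.
\item The Main Theorem of Farrell and Ontaneda \cite{FO3} says that $F_{\bS^k}$ is in general not one-to-one for $k=2p-4$, $p$ prime. Their examples are finite covers of arbitrary closed hyperbolic manifolds of dimension $n>\max\{3k+8,2k+9\}$. Their proof, the only one we know of, uses Igusa's stability theorem, Waldhausen's $A$-theory, Hatcher's spectral sequence, surgery and controlled topology.
\end{enumerate}

We prove the theorem in item 3 without these tools, and in a wider range of dimensions.

{\bf Main Theorem.} {\it Let $p$ be prime and $k=2p-4$. Let $n\geq 9$, or $n\geq 7$ if $p=2$. Every closed hyperbolic $n$-manifold has a finite cover $M$ for which $F_{\bS^k}:\pi_k\To(M)\to\pi_k\cT(M)$ is not one-to-one.}

The precise results are Theorems A, B and C. Throughout, $m=n-1$ and $I=[0,1]$. We represent elements of $\pi_k$ by maps on $I^k$ that send $\p I^k$ to the base point, where $\p I^0=\emptyset$. Let $G_m$ be the space of continuous maps $\bS^{m-1}\to\R^m\setminus\{0\}$, based at the inclusion. Suspension gives a homomorphism (see Section 1.1)
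$$\deg:\ \pi_k(\Omega G_m)=\pi_{k+1}(G_m)\longrightarrow\pi^s_{k+1}.$$
Let $\gamma$ be an embedded closed geodesic in a closed hyperbolic $n$-manifold $M$, and let $\omega(\gamma)$ be the radius of its largest embedded open normal tube. In Section 2.1 we write down a based map $\Theta_\gamma:\To(M)\to\Omega G_m$. We will realize the classes $\alpha$ that satisfy
$$\alpha\in\pi^s_{k+1}\ \text{ is the stable class of an element of }\pi_{k+1+i}(\bS^i),\ \text{ and }\ n\geq 2i+3.\eqno(*)$$

{\bf Theorem A.} {\it Assume $(*)$, with $k\geq0$. For each compact interval $\Lambda\subset(0,\infty)$ there is a number $R$ with the following property. If $M$ is a closed hyperbolic $n$-manifold and $\gamma\subset M$ is an embedded closed geodesic with length in $\Lambda$ and $\omega(\gamma)>R$, then $\alpha$ is in the image of}
$$\pi_k\mo(M)\longrightarrow\pi_k\To(M)\xrightarrow{\ \Theta_\gamma\ }\pi_k(\Omega G_m)\xrightarrow{\ \deg\ }\pi^s_{k+1}.$$

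{\bf Theorem B.} {\it Suppose that $k\in\{0,1\}$ and $n\geq7$, or that $k=2p-4$ with $p$ an odd prime and $n\geq 9$. For each $\Lambda$ there is an $R$ such that, for $M$ and $\gamma$ as in Theorem A, the quotient map $\mo(M)\to\To(M)$ is nontrivial on $\pi_k$ and on reduced integral homology $\widetilde H_k$.}

{\bf Addendum to Theorems A and B.} {\it Given $\epsilon>0$, both theorems hold for the spaces of metrics with $-1-\epsilon<sec\leq-1$, with $R$ depending also on $\epsilon$.}

A shortest closed geodesic is embedded, and its tube can be made arbitrarily wide in a finite cover without changing its length (Section 1.3). So we have:

{\bf Corollary.} {\it For $k$ and $n$ as in Theorem B, every closed hyperbolic $n$-manifold has a finite cover $M$ for which the conclusions of Theorem B hold. In particular, for $n\geq 7$ it has a finite cover $M$ with $\To(M)$ not path connected.}

The Main Theorem follows. Indeed, a class in $\pi_k\To(M)$ that comes from $\mo(M)$ is killed by $F_{\bS^k}$, because $\met(M)$ is convex.

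{\bf Remarks.}

{\bf 1.} Theorems A and B of \cite{FO3} assume a condition on pseudoisotopy spaces, which is verified there for $k=0,1,2p-4$. Our Theorem B gives their conclusions in all these cases. We neither use nor prove that condition, and $\gamma$ need not have trivial normal bundle.

{\bf 2.} Those theorems are worded for geodesics of length $\leq\ell$. However, the curvature estimate behind them \cite[Lemma 1.2.2]{FO3} is for length exactly $\ell$, and the authors quote the result in that form in \cite[Section 2]{FO4}. Our $R$ is uniform over compact intervals of lengths. We do not claim uniformity as the length tends to $0$, and the Main Theorem does not involve it.

The topological part of the proof takes place in the upper half space $\bH^n=\R^m\times(0,\infty)$, with metric $g_0=(|dx|^2+dy^2)/y^2$. By a {\it contraction} we mean a linear map $A=\lambda T$ with $0<\lambda<1$ and $T\in O(m)$. It acts on $\bH^n$ by the isometry $(x,y)\mapsto(Ax,\lambda y)$.

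{\bf Theorem C.} {\it Assume $(*)$. Every contraction has a compact neighborhood $\cA$, in the space of contractions, with the following property. For $A\in\cA$ and $u\in I^k$ there are a homeomorphism $f_u$ of $\R^m$ and a diffeomorphism $\Phi_u$ of $\bH^n$, both commuting with $A$ and equal to the identity for $u\in\p I^k$, such that:}
\begin{enumerate}
\item {\it $\Phi_u$ depends smoothly on $(A,u)$ and fixes the vertical axis $x=0$ pointwise.}
\item {\it $\Phi_u^{\pm1}(x,y)=(f_u^{\pm1}(x),y)$ whenever $|x|\geq\lambda^{-2}y$.}
\item {\it The family in $G_m$ given by}
$$x\longmapsto(1-sA)^{-1}\big(x-f_u(sAf_u^{-1}(x))\big),\qquad (u,s)\in I^k\times I,$$
{\it has degree $\pm\alpha$.}
\end{enumerate}

{\bf Remark on sources.} The geometric plan is that of \cite{FO3}: alter the metric in a wide tube by a diffeomorphism of $\bS^1\times\bS^{n-2}$ that extends over the solid torus, and detect the change through endpoints of rays. Slow interpolation of metrics goes back to \cite{FJ1}. What we add is the invariant $\Theta_\gamma$ and its direct evaluation.

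The degree we use is Dold's fixed point index for families \cite{Do}. Its use was suggested by the description of Nil terms through nilpotent endomorphisms \cite{KW}, by their detection through traces \cite{GKM}, and by the link between parametrized fixed point theory and pseudoisotopies \cite{GN}. The maps $f_u$ are close in spirit to Farrell's construction described in \cite[pp.~9--10]{Ha}, to the families of self-embeddings in \cite{BRW}, and to the barbell diffeomorphisms in \cite{BG}. We use no result from these last six papers.

\section*{Section 1. Preliminaries.}

\subsection*{1.1. The degree of a family of maps.}

This subsection recalls the basic properties of Dold's index \cite{Do}. For a compact set $U\subset\R^m$ let $\cM(U)$ be the space of continuous maps $\psi:U\to\R^m$ with no zeros on the frontier $\p U$. Put $\rho_U(x)=\operatorname{dist}(x,\R^m\setminus U)$. Then $\psi/\rho_U$, extended by $\infty$ outside $\Int U$, is a based self-map of $\bS^m=\R^m\cup\{\infty\}$. This defines a map
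$$\cM(U)\longrightarrow\Omega^m\bS^m\longrightarrow Q\bS^0=\operatorname{colim}_N\Omega^N\bS^N.$$
A continuous family $\psi_b\in\cM(U)$, $b\in\bS^d$, $d\geq1$, therefore has a class in the group of free homotopy classes $[\bS^d,Q\bS^0]=\Z\oplus\pi_d^s$. We write $\deg(\psi,U)\in\pi^s_d$ for its second component. A family over $I^d$ that is constant on $\p I^d$ counts as a family over $\bS^d$. On $\pi_d\cM(U)$, with any base point, $\deg$ is a homomorphism.

Let $D$ be the closed unit ball of $\R^m$. Restriction $\cM(D)\to G_m$ is a homotopy equivalence, with inverse given by coning, since maps that agree on $\p D$ are linearly homotopic. This gives a map $G_m\to Q\bS^0$ and the homomorphism $\deg$ of the Introduction. We need four properties.

\begin{enumerate}
\item[(D1)] Constant families have degree $0$. The degree is unchanged by homotopies with no zeros on $\p U$, during which $U$ may move by an ambient isotopy. Composing with a fixed invertible linear map changes it at most by a sign.
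\item[(D2)] Let $U_1,U_2\subset U$ be compact, possibly empty, with disjoint interiors that together contain all the zeros. Then $\deg(\psi,U)=\deg(\psi,U_1)+\deg(\psi,U_2)$.
\item[(D3)] Taking the product of $\psi$ with the inclusion of the unit ball of some $\R^j$ does not change the degree.
\item[(D4)] Let $b\mapsto a_b$ represent an element of $\pi_d(\Omega^i\bS^i)=\pi_{d+i}(\bS^i)$ with stable class $\alpha$. If $U\subset\R^{i+1}$ is a ball about $0$ and $\psi_b(v)=a_b(v/|v|)$ on $\p U$, then $\deg(\psi,U)=\pm\alpha$.
\end{enumerate}

Property (D1) is immediate. For (D2), deform $\rho_U$ linearly to $\rho_{U_1}+\rho_{U_2}$. The maps then factor through the fold map $\bS^m\vee\bS^m\to\bS^m$, which stably is addition. In (D3) the self-maps of the sphere are suspended $j$ times, up to a similar change of denominators. In (D4) we may take $\psi_b$ to be the cone on $a_b$, and then $\psi_b/\rho_U$ is the suspension of $a_b$.

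\subsection*{1.2. Rays and their endpoints.}

For $K\geq1$ let $\cG_K$ be the space of Riemannian metrics $g$ on $\bH^n$ with
$$K^{-2}g_0\leq g\leq K^2g_0\qquad\text{and}\qquad sec(g)\leq-1/K.$$
We give it the topology of smooth convergence {\it on compact sets}. The following facts about $g\in\cG_K$ are standard \cite[II.8, II.9, III.H.1, III.H.3]{BH}.

\begin{enumerate}
\item[(G1)] The identity of $\bH^n$ identifies the ideal boundary of $g$ with $\R^m\cup\{\infty\}$. So a nonzero tangent vector $v$ spans a $g$-ray with an endpoint $\End_g(v)\in\R^m\cup\{\infty\}$. At each $z\in\bH^n$ there is exactly one $g$-unit vector $V_g(z,\xi)$ with a given endpoint $\xi$.
\item[(G2)] There is exactly one $g$-geodesic $L_g$ from $\infty$ to $0$. By the Morse lemma, its Hausdorff distance from the vertical axis is bounded in terms of $K$.
\item[(G3)] Let $x\in\R^m\setminus\{0\}$. As $z$ runs along $L_g$ from $\infty$ to $0$, the angle between $V_g(z,x)$ and $V_g(z,0)$ increases strictly from $0$ to $\pi$. (Strictness says that the two finite angles of a triangle with one ideal vertex add up to less than $\pi$.)
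\end{enumerate}

{\bf Lemma 1.2.1.} {\it For $g\in\cG_K$, the point $\End_g(v)$ is continuous in $(g,v)$, and the vector $V_g(z,\xi)$ is continuous in $(g,z,\xi)$.}

{\bf Proof.} Use the ball model, with center $o$ and hyperbolic distance $d$. The Euclidean length of a vector at $z$ is at most $2e^{-d(o,z)}$ times its hyperbolic length. A unit speed $g$-ray $\beta$ from $z$ has hyperbolic speed at most $K$, and $d(z,\beta(t))\geq t/K$. Integrating its Euclidean speed gives
$$|\beta(t)-\beta(\infty)|\leq 2K^2e^{\,d(o,z)-t/K}.$$
Thus $\End_g(v)$ is a locally uniform limit of the functions $\beta(t)$, which are continuous in $(g,v)$.

If $(g_j,z_j,\xi_j)\to(g,z,\xi)$, the vectors $V_{g_j}(z_j,\xi_j)$ stay in a compact set. By the first part, each of their limit points is a $g$-unit vector at $z$ with endpoint $\xi$, so it is $V_g(z,\xi)$.\eop

\subsection*{1.3. Closed geodesics and finite covers.}

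Let $\gamma\subset M$ be an embedded closed geodesic of length $\ell$. We fix an identification $M=\bH^n/\Gamma$ under which the vertical axis covers $\gamma$. The stabilizer of the axis in $\Gamma$ is then generated by a contraction $A$ with $\lambda=e^{-\ell}$.

Given $R$, there is a finite cover in which $\gamma$ has a lift of length $\ell$ with $\omega>R$ \cite[Cor.~3.3]{FJ2}. Here is the argument. The elements of $\Gamma\setminus\langle A\rangle$ that carry the axis to within distance $2R$ of itself form finitely many double cosets $\langle A\rangle B_j\langle A\rangle$. No $B_j$ commutes with $A$, since it does not preserve the axis. As $\Gamma$ is residually finite, it has a finite quotient in which all the commutators $[A,B_j]$ survive. The preimage of the cyclic group generated by the image of $A$ contains $A$ and misses these double cosets, so it defines the required cover.

\section*{Section 2. Proof of Theorems A and B.}

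In this section we assume Theorem C.

\subsection*{2.1. The map $\Theta_\gamma:\To(M)\to\Omega G_m$.}

Let $g\in\cG_K$ and $x\in\R^m\setminus\{0\}$. By (G3) there is exactly one point $z=z_g(x)$ of $L_g$ at which $V_g(z,x)$ is perpendicular to $L_g$. Turning this vector toward $V_g(z,0)$ gives a path at infinity:
$$c^g_s(x)=\End_g\Big(2s\,V_g(z,x)+(1-s^2)\,V_g(z,0)\Big),\qquad s\in I.$$
The vector never points along $-V_g(z,0)=V_g(z,\infty)$, so the path lies in $\R^m$. It runs from $c_0^g(x)=0$ to $c_1^g(x)=x$.

{\bf Lemma 2.1.1.}
\begin{enumerate}
\item {\it $c^g_s(x)$ is continuous in $(g,s,x)\in\cG_K\times I\times(\R^m\setminus\{0\})$.}
\item {\it $c^{g_0}_s(x)=sx$.}
\item {\it Let $\Phi:(\bH^n,g)\to(\bH^n,g')$ be an isometry up to a constant factor, whose boundary map $f$ fixes $0$ and $\infty$. Then $c_s^{g'}=f\circ c_s^g\circ f^{-1}$.}
\item {\it If $g$ is invariant under a contraction $A$, then $c^g_s(Ax)\neq x$ for all $s$ and $x$.}
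\end{enumerate}

{\bf Proof.} 1. By Lemma 1.2.1 it suffices to show that $z_g(x)$ is continuous. Let $(g_j,x_j)\to(g,x)$. By (G2) we can parametrize the $L_{g_j}$ by arc length so that the points $L_{g_j}(0)$ stay in a compact set. Any subsequence then has a further subsequence along which these geodesics converge to a $g$-geodesic. By Lemma 1.2.1 the limit is $L_g$, and the angle functions of (G3) converge pointwise. These functions and their limit are strictly increasing, so the parameters at which they equal $\pi/2$ converge too. Hence $z_{g_j}(x_j)\to z_g(x)$.

2. Here $z=(0,|x|)$, and the circular arc from $z$ to $(sx,0)$ that meets the boundary orthogonally has initial direction $(2sx,-(1-s^2)|x|)$.

3. The map $\Phi$ preserves geodesics and angles.

4. The isometry $A$ translates $L_g$ toward $0$, and $z_g(Ax)=Az_g(x)$. Seen from this point, the angle between $x$ and $0$ exceeds $\pi/2$, by (G3). The angle between $c_s^g(Ax)$ and $0$ is at most $\pi/2$.\eop

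For a contraction $A$ and an $A$-invariant $g\in\cG_K$ define
$$\Theta(A,g)(s)(x)=(1-sA)^{-1}\big(x-c_s^g(Ax)\big),\qquad s\in I,\ x\in\bS^{m-1}.$$
This is never zero, and it equals $x$ when $s=0$ or $s=1$. So $\Theta(A,g)\in\Omega G_m$. It depends continuously on $(A,g)$, and $\Theta(A,g_0)$ is the constant loop.

Now take $M$, $\gamma$ and $A$ as in Section 1.3. For $g\in\mo(M)$, with lift $\tilde g$ to $\bH^n$, put $\Theta_\gamma(g)=\Theta(A,\tilde g)$. Since $M$ is compact, each $g$ has a neighborhood that lifts into a single $\cG_K$, so $\Theta_\gamma$ is continuous. An element of $DIFF_0(M)$ has a lift at bounded distance from the identity, and the boundary map of this lift is the identity. By item 3 of the Lemma, $\Theta_\gamma$ is constant on the orbits of $\R^+\times DIFF_0(M)$. It therefore descends to a continuous based map $\Theta_\gamma:\To(M)\to\Omega G_m$.

\subsection*{2.2. A family of metrics.}

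Take $\cA$, $f_u$ and $\Phi_u$ from Theorem C. All estimates below are uniform over the compact set of pairs $(A,u)\in\cA\times I^k$, and we omit $A$ from the notation for the metrics.

The metric $\bar g_u=(\Phi_u)_*g_0$ is $A$-invariant and has curvature $-1$. Where $|x|>\lambda^{-2}y$ it is
$$\bar g_u=\frac{\sigma_u(x)+dy^2}{y^2},\qquad\text{with }\ \sigma_u=(f_u)_*|dx|^2.$$
Let $N_r=\{|x|\leq e^ry\}$. For $r>0$ this is the tube about the vertical axis of radius $\operatorname{arcsinh}(e^r)<r+1$. Fix a smooth $\chi:\R\to I$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $e^r>\lambda^{-2}$ put
$$g_{u,r}=\chi_r\,\bar g_u+(1-\chi_r)\,g_0,\qquad\chi_r(x,y)=\chi\Big(\frac1r\log\frac{|x|}{y}\Big),$$
with $\chi_r=1$ on the axis. This metric is $A$-invariant. It equals $\bar g_u$ on $N_r$ and $g_0$ outside $N_{2r}$, and for $u\in\p I^k$ it is $g_0$ everywhere.

{\bf Lemma 2.2.1.} {\it The sectional curvatures of $g_{u,r}$ are $-1+O(1/r)$. There is a $K$ such that $\bar g_u$ and $g_{u,r}$ lie in $\cG_K$ for all $(A,u)$ and all large $r$.}

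{\bf Proof.} On $N_r$ the curvature is $-1$. Let $(x_0,y_0)\notin N_r$. Applying a power of $A$ we may assume $\lambda\leq|x_0|\leq1$, so that $y_0<e^{-r}$. In the coordinates $x=x_0+y_0X$, $y=y_0Y$ the metric is
$$\frac{P(X,Y)+dY^2}{Y^2},$$
where $P$ is the quadratic form in $dX$ with matrix $\chi_r\,\sigma_u(x_0+y_0X)+(1-\chi_r)\,\mathrm{Id}$. At $(X,Y)=(0,1)$ this matrix lies in a fixed compact set of positive definite matrices, and its first and second derivatives are $O(1/r)$. If $P$ were constant, a linear change of $X$ would turn the metric into $g_0$. Sectional curvature is a smooth function of the plane and the $2$-jet of the metric, so it is $-1+O(1/r)$.

The region $|x|\leq\lambda^{-2}y$ is compact modulo $A$. The eigenvalues of $\sigma_u$ are $A$-invariant functions on $\R^m\setminus\{0\}$, which is also compact modulo $A$. Hence $K^{-2}g_0\leq\bar g_u\leq K^2g_0$ for some $K\geq2$, and the convex combinations $g_{u,r}$ obey the same bounds.\eop

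The boundary map of $\Phi_u$ is $f_u$, and it fixes $0$ and $\infty$. Items 2 and 3 of Lemma 2.1.1 give $c_s^{\bar g_u}(Ax)=f_u(sAf_u^{-1}(x))$. So item 3 of Theorem C says that
$$\deg\big[u\mapsto\Theta(A,\bar g_u)\big]=\pm\alpha.\eqno(1)$$
The next lemma shows that the metric far from the axis does not affect this class. It deals at once with the interpolation region and with all the other lifts of a tube in $M$.

{\bf Lemma 2.2.2.} {\it For all large $r$ the following holds. If $(A,u)\in\cA\times I^k$, and $g\in\cG_K$ is $A$-invariant and equals $\bar g_u$ on $N_r$, then at every point of $I\times\bS^{m-1}$}
$$|\Theta(A,g)-\Theta(A,\bar g_u)|<|\Theta(A,\bar g_u)|.$$

{\bf Proof.} Otherwise there are counterexamples $(A_j,u_j,g_j)$ with $r_j\to\infty$, and we may assume $(A_j,u_j)\to(A,u)$. Every compact subset of $\bH^n$ lies in $N_{r_j}$ for large $j$. So both $g_j$ and $\bar g_{u_j}$ converge to $\bar g_u$ in $\cG_K$. By the continuity of $\Theta$, the left side tends uniformly to $0$ while the right side stays bounded away from $0$. This is a contradiction.\eop

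\subsection*{2.3. End of the proof of Theorems A and B.}

{\bf Proof of Theorem A.} The contractions with $-\log\lambda\in\Lambda$ form a compact set, which is covered by finitely many neighborhoods $\cA$. So it suffices to find $R$ when the contraction $A$ of $\gamma$ lies in a given $\cA$. Choose $r$ large enough for Lemmas 2.2.1 and 2.2.2, and put $R=2r+1$.

If $\omega(\gamma)>R$, a neighborhood of $N_{2r}/\langle A\rangle$ embeds in $M$. Let $g_u$ be the metric on $M$ that equals $g_{u,r}$ there and is the given hyperbolic metric elsewhere. The family $g_u$ represents an element of $\pi_k\mo(M)$.

Near each point, the lift $\tilde g_u$ is either $g_0$ or a translate of $g_{u,r}$ by an element of $\Gamma$. So it lies in $\cG_K$. It equals $\bar g_u$ on $N_r$. By Lemma 2.2.2 the linear homotopy from $\Theta_\gamma(g_u)$ to $\Theta(A,\bar g_u)$ stays in $\Omega G_m$, and it is stationary for $u\in\p I^k$. By (1), the family $g_u$ maps to $\pm\alpha$. The sign does not matter, since the image is a subgroup when $k>0$, and $\pi_1^s=\Z/2$.\eop

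{\bf Proof of Theorem B.} We use these classical facts \cite{Se,To}.
\begin{itemize}
\item The Hopf map $\eta\in\pi_3(\bS^2)$ and the composite $\eta^2\in\pi_4(\bS^2)$ are stably nonzero.
\item For an odd prime $p$, the group $\pi_{2p}(\bS^3)$ contains an element $\alpha_1$ whose stable class in $\pi^s_{2p-3}$ has order $p$. For $0<j<2p-3$ the group $\pi_j^s$ is finite of order prime to $p$.
\end{itemize}
Apply Theorem A to $\alpha=\eta$ or $\eta^2$ with $i=2$, or to $\alpha=\alpha_1$ with $i=3$. This gives the statement about $\pi_k$.

For homology, compose $\Theta_\gamma$ with the map $\Omega G_m\to\Omega Q\bS^0$ of Section 1.1. By naturality it is enough to see that $\alpha\in\pi_k(\Omega Q\bS^0)=\pi^s_{k+1}$ has nonzero Hurewicz image. This is clear for $k=0$, and also for $k=1$ because the fundamental group is abelian. For $k=2p-4>0$, the base component of $\Omega Q\bS^0$ is an $H$-space whose homotopy groups below degree $k$ are finite of order prime to $p$. By the Hurewicz theorem modulo this Serre class \cite[Ch.~9, Sec.~6]{Sp}, the kernel of the Hurewicz map in degree $k$ has order prime to $p$. So it does not contain $\alpha_1$.\eop

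{\bf Proof of the Addendum.} Multiply $g_u$ by the positive number $-\max sec(g_u)$, which is continuous in $u$ and equals $1$ on $\p I^k$. This does not change $\Theta_\gamma(g_u)$. By Lemma 2.2.1 the new curvatures lie in $[-1-O(1/r),-1]$, so it suffices to increase $r$.\eop

\section*{Section 3. Proof of Theorem C.}

The construction starts from the following lemma, proved in Section 4. The set $U$ will be a thickened $i$-sphere, which the embeddings $h_{u,t}A$ wrap around itself according to $\alpha$. We write $1$ for the identity map.

{\bf Lemma 3.1.} {\it Assume $(*)$ and let $A$ be a contraction. There are a compact set $U\supset D$ and a smooth family $h_{u,t}$, $(u,t)\in I^k\times\R$, of diffeomorphisms of $\R^m$ such that:}
\begin{enumerate}
\item[(a)] {\it The $h_{u,t}$ fix $0$ and are supported in one compact subset of $\Int U$. We have $h_{u,t}=1$ if $t\leq0$ or $u\in\p I^k$, and $h_{u,t}=h_{u,1}$ if $t\geq1$.}
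\item[(b)] {\it $AU\subset\Int D$, and the $h_{u,1}$ are all the identity on one neighborhood of $AU$.}
\item[(c)] {\it The family $1-h_{u,t}A\in\cM(U)$, $(u,t)\in I^{k+1}$, has degree $\pm\alpha$.}
\end{enumerate}

By (a) and (b), the family in (c) does lie in $\cM(U)$ and is constant on $\p I^{k+1}$. If we keep $U$ and $h$ and move $A$ slightly, then (b) persists, and so does (c), by (D1). Let $\cA$ be a compact neighborhood on which both hold. From now on $A$ is any element of $\cA$.

{\bf The maps $f_u$ and $\Phi_u$.} The sets $U_j=A^jU$, $j\in\Z$, satisfy $U_{j+1}\subset\Int U_j$. They exhaust $\R^m$ as $j\to-\infty$ and shrink to $0$ as $j\to\infty$. For $t\in(-\infty,\infty]$ define
$$f_{u,t}=\prod_{j\in\Z}A^j\,h_{u,t-j}\,A^{-j},\qquad f_u=f_{u,\infty},$$
where $h_{u,\infty}=h_{u,1}$. The $j$-th factor is supported in $\Int U_j$. It is supported in $\Int U_j\setminus U_{j+1}$ if $j\leq t-1$, and it is the identity if $j\geq t$. So the factors have disjoint supports. For finite $t$ the product is locally finite, and $f_{u,t}$ is a diffeomorphism depending smoothly on $(A,u,t)$. From the definition we read off:
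\begin{enumerate}
\item[(i)] $f_{u,t}(0)=0$ and $f_{u,t+1}A=Af_{u,t}$.
\item[(ii)] If $t\geq j$, then $f_{u,t}$ preserves $U_j$ and agrees with $f_u$ outside $U_j$.
\item[(iii)] If $0\leq t\leq1$, then $f_{u,t}=h_{u,t}$ on $U$.
\end{enumerate}
By (ii), $f_{u,t}^{\pm1}\to f_u^{\pm1}$ uniformly as $t\to\infty$. So $f_u$ is a homeomorphism, and by (i) it commutes with $A$. Define
$$\Phi_u(x,y)=(f_{u,t}(x),y),\qquad\text{where }y=\lambda^t.$$
By (i) this diffeomorphism commutes with $A$ and fixes the vertical axis. Let $j$ be the integer part of $t$. By (b), points of $U_j$ have norm less than $\lambda^{j-1}\leq\lambda^{-2}y$. So (ii) gives item 2 of Theorem C. Both $f_u$ and $\Phi_u$ are the identity for $u\in\p I^k$.

{\bf The degree.} For $(u,s,t)$ in the cube $I^k\times I\times[0,\infty]$ consider the following maps on $U$:
$$\phi_{u,s,t}=f_{u,t}\circ sA\circ f_{u,\max(t-1,0)}^{-1},\qquad\psi_{u,s,t}=(1-sA)^{-1}(1-\phi_{u,s,t}).$$
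By (ii) and (b), $\phi_{u,s,t}$ sends $U$ into $\Int U$. So $\psi$ is a continuous map from the cube to $\cM(U)$. By (i) and (iii) we have $\phi_{u,s,t}=sA$, and hence $\psi_{u,s,t}=1$, in each of the cases
$$u\in\p I^k;\qquad s=0;\qquad t=0;\qquad s=1\text{ and }t\geq1.$$
The rest of the boundary of the cube consists of two $(k+1)$-cubes, $\{t=\infty\}$ and $\{s=1,\ t\leq1\}$. The restrictions of $\psi$ to these two therefore represent equal or inverse elements of $\pi_{k+1}(\cM(U),1)$.

On the second of them $\psi=(1-A)^{-1}(1-h_{u,t}A)$, by (iii). This has degree $\pm\alpha$, by (c) and (D1). On the first,
$$\psi_{u,s,\infty}(x)=(1-sA)^{-1}\big(x-f_u(sAf_u^{-1}(x))\big).$$
The only zero of this map is $x=0$, so by (D2) its degrees on $U$ and on $D$ agree. This is item 3 of Theorem C.\eop

\section*{Section 4. Proof of Lemma 3.1.}

{\bf Step 1. A family of embeddings.} Fix $v_0\in\bS^i$. By $(*)$ we can represent $\alpha$ by a smooth family of maps $a_b:(\bS^i,v_0)\to(\bS^i,v_0)$, $b\in I^{k+1}$, with $a_b$ the constant map for $b$ near $\p I^{k+1}$. Since $m\geq2i+2$, we can write points of $\R^m$ as $(v,w,w')\in\R^{i+1}\times\R^{i+1}\times\R^{m-2i-2}$. Put
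$$W=\big\{\tfrac12\leq|v|\leq\tfrac32,\ \ |(w,w')|\leq1\big\},\qquad o=(v_0,0,0).$$
With $\delta=1/10$, and with $J\in O(i+1)$ to be chosen, define on $\{v\neq0\}$ the H\'enon-type maps
$$e_b(v,w,w')=\big(a_b(v/|v|)+\delta Jw,\ \ \delta(v-v_0),\ \ \delta w'\big).$$
Each $e_b$ is an open embedding: the last two components determine $v$ and $w'$, and the first then determines $w$. It fixes $o$ and sends $W$ into $\Int W$. For $b$ near $\p I^{k+1}$ it is the restriction of one similarity $e_*$ of $\R^m$, of ratio $\delta$. Choose $J$ so that $e_*$ and $A$ have the same effect on orientation.

{\bf Step 2. The degree of $1-e_b$ on $W$ is $\pm\alpha$.} This is a case of the Lefschetz formula for families, and we check it directly. As $\delta$ decreases to $0$, the maps $e_b$ continue to send $W$ into $\Int W$. So by (D1) and (D3) we need the degree of $v-a_b(v/|v|)$ on the shell $\frac12\leq|v|\leq\frac32$. Extend this family over the ball $|v|\leq\frac32$ by
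$$v\longmapsto v-\min(1,2|v|)\,a_b(v/|v|).$$
On the sphere $|v|=\frac32$ the linear homotopy to $v$ has no zeros, so the degree on the large ball is $0$. On the sphere $|v|=\frac12$ the linear homotopy to $-a_b(v/|v|)$ has no zeros, so the degree on the small ball is $\pm\alpha$, by (D1) and (D4). By (D2), the degree on the shell is $\mp\alpha$.

{\bf Step 3. Replacing $e_*$ by $A$.} The set $W$ contains the closed ball of radius $\frac12$ about $o$, and lies in the open ball of radius $3$ about $o$. Fix $\mu\in(1,\lambda^{-1})$. Let $\kappa$ be the translation taking $o$ to $0$, followed by a radial diffeomorphism that takes the radii $\frac12$ and $3$ to $1$ and $\mu$. Then $\kappa$ is isotopic to the identity, and $U=\kappa(W)$ satisfies $D\subset U\subset\Int\mu D$. In particular $AU\subset\Int D$.

Both $\kappa e_*\kappa^{-1}$ and $A$ embed the ball $\mu D$ in $\Int D$, with the same orientation. The disc theorem \cite[Ch.~8, Thm.~3.1]{Hi} says that two such embeddings differ by a compactly supported ambient isotopy of $\Int D$. Let $C$ be the end of this isotopy, extended by the identity, so that $C\kappa e_*\kappa^{-1}=A$ on $\mu D$. Note that $C(0)=0$. Put
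$$E_b=C\kappa e_b\kappa^{-1}.$$
These maps embed a fixed open neighborhood $O\subset\mu D$ of $U$ into $\Int U$. They fix $0$, and they equal $A$ for $b$ near $\p I^{k+1}$. Undoing the isotopy of $C$, and then that of $\kappa$, creates no fixed points on the frontier. So $\deg(1-E_b,U)=\pm\alpha$, by (D1) and Step 2.

{\bf Step 4. Isotopy extension.} Write $b=(u,t)$. Choose a smooth function $\zeta$ with compact support in $O$ and equal to $1$ near $U$. Define a time-dependent vector field by
$$Z_{u,t}\big(E_{u,t}(x)\big)=\zeta(x)\,\p_tE_{u,t}(x),\qquad x\in O,\ t\in I,$$
and let it be zero at all other points and times. It is smooth, is supported in one compact subset of $\Int U$, and vanishes for $u\in\p I^k$. Let $h_{u,t}$ be its flow, with $h_{u,0}=1$.

Where $\zeta(x)=1$, the path $t\mapsto E_{u,t}(x)$ is an integral curve starting at $Ax$. So $h_{u,t}A=E_{u,t}$ near $U$ for $t\in I$. Now (a) holds because $E_{u,t}(0)=0$, (b) holds because $E_{u,1}=A$, and (c) is the conclusion of Step 3.\eop

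\end{document}
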